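\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Variational problems with a single period]{Strict convexity and minimal laminations\\ for variational problems with a single period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study integrals $\int F(x,u,Du)\,dx$ that are uniformly convex in the gradient and periodic in the scalar unknown $u$, without the periodicity in $x$ on which Moser's theory of minimal solutions rests. We show that the effective Lagrangian is strictly convex for every measurable dependence on $x$. The modulus of convexity is universal, of order $e^{-C/\delta}$, and this order is optimal. For stationary ergodic media we deduce that, in any dimension, each slope is almost surely realized by a totally ordered family of entire minimizers. This family is a function of the medium alone and carries all ergodic stationary minimizers of that slope.
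\end{abstract}
\maketitle

\section{Introduction}

Consider the functional
\[
\int F(x,u,Du)\,dx,\qquad u:\R^n\to\R,
\]
where $F$ is uniformly convex and of quadratic growth in the last variable. Because of the dependence on $u$, the functional is not convex. We are interested in its \emph{minimizers}, the entire functions whose energy cannot be lowered by a compactly supported perturbation. We are also interested in the \emph{effective Lagrangian} $\sigma(\alpha)$, the least energy per unit volume of a graph with mean slope $\alpha$.

When $F$ is smooth and periodic in all the $n+1$ variables $(x,u)$, these objects are described by a higher dimensional form of Aubry--Mather theory. Moser \cite{Mo86} constructed minimizers of every slope, at bounded distance from a plane. Bangert \cite{Ba87,Ba89} described the ordered families, or laminations, that they form. Senn \cite{Se} proved that $\sigma$ is strictly convex. For periodic perimeter functionals the corresponding results can be found in \cite{CdL,CGN}.

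The problem we address is whether this theory survives when the medium is not periodic in $x$. A typical case is the random phase sine--Gordon energy
\[
F(x,u,p)=\tfrac12|p|^2+a(x)\cos 2\pi\big(u-\vartheta(x)\big),
\]
with $a$ and $\vartheta$ quasi-periodic or random. For $n=1$ the variable $x$ is a time, and minimizers of random Lagrangians of this kind were analyzed in \cite{EKMS}. For $n\ge2$, as far as we know, neither the strict convexity of $\sigma$ nor the existence of minimizers with a prescribed slope was available for general stationary ergodic $F$. The periodic proofs do not adapt. They use rational slopes and a uniform bound on the distance from a plane, and outside the periodic setting there is no such bound (Example \ref{ex3}).

We show that the single period in $u$ is enough. With no assumption on the dependence on $x$ beyond measurability, we prove in Theorem \ref{convex} that
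\[
\sigma(\alpha)+\sigma(\beta)-2\sigma\Big(\frac{\alpha+\beta}2\Big)\ \ge\ c\,M^2\exp\Big(-\frac{CM}{|\alpha-\beta|}\Big),\qquad M=1+|\alpha|+|\beta|,
\]
where $c$ and $C$ depend only on the dimension and on the structure constant of $F$. This extends Senn's theorem to arbitrary media and makes it quantitative. The same inequality holds for every $\Gamma$--limit of functionals $\int F(x/\eps,u/\eps,Du)\,dx$, of the type studied in \cite{BDM} (Theorem \ref{gamma}). The exponential order cannot be improved, and strict convexity can fail if $F$ is only quasi-periodic in $u$.

We then turn to stationary ergodic media. For each slope $\alpha$ we construct a random closed set of minimizers which is totally ordered, covariant under translations, and made up of functions $\alpha\cdot x+o(|x|)$. It contains almost surely every ergodic stationary minimizer of slope $\alpha$, even one that involves additional randomness (Theorem \ref{lamination}).

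Both results come from one pointwise inequality. Given two functions, we sort their integer translates by height and then push consecutive sheets slightly apart. Sorting leaves the energy unchanged, and the push gains energy at each crossing. Cutting and regluing crossing graphs is the classical tool of Aubry--Mather theory. Its use to average two surfaces of different slopes is also the basis of the strict convexity theorems of Sheffield \cite{Sh} and Lammers--Tassy \cite{LT} for lattice models at positive temperature. The push replaces the strong maximum principle, and its profile is modelled on the logarithmic test function of \cite{Mo61}. To collect all stationary minimizers in one random set we take a convex combination of a dense sequence, as Davini and Siconolfi \cite{DS} do with subsolutions in their study of the random Aubry set.

Section \ref{prel} contains notation and the known results that we use, and Section \ref{class} introduces the class of Lagrangians. Strict convexity is proved in Section \ref{sep} and laminations are constructed in Section \ref{rand}. Section \ref{open} lists what remains unsettled. The Appendix contains the examples.

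\section{Preliminaries}\label{prel}

The following symbols are used throughout.
\[
\begin{array}{ll}
Q_R & \text{the open cube }(-R/2,R/2)^n\\
|E| & \text{the Lebesgue measure of }E\subset\R^n\\
F[u] & \text{the function }x\mapsto F(x,u(x),Du(x))\\
X & \text{the Polish space }L^2_\loc(\R^n)/\Z\\
{}[u] & \text{the class of }u\text{ in }X\\
\EE_\mu & \text{the mean with respect to a probability measure }\mu
\end{array}
\]

Let $F(x,u,p)$ be measurable in $x$, continuous in $(u,p)$ and convex in $p$, with
\begin{equation}\label{growth}
A^{-1}|p|^2-A\le F(x,u,p)\le A(1+|p|^2).
\end{equation}
On a bounded open set $U$, the functional $u\mapsto\int_UF[u]$ is continuous in $H^1(U)$. When it is set to $+\infty$ outside $H^1(U)$, it is lower semicontinuous in $L^2(U)$; see \cite{Gi}. A function $u\in H^1_\loc(\R^n)$ is a \emph{minimizer} if
\[
\int_{Q_R}F[u]\le\int_{Q_R}F[u+\varphi]\qquad\text{for all }R>0\text{ and }\varphi\in H^1_0(Q_R).
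\]
The regularity theorem of Giaquinta and Giusti \cite{GG}, see also \cite[Chapters 6 and 7]{Gi}, reads as follows.

\begin{theorem}\label{GG}
There is $\gamma=\gamma(n,A)>0$ such that every minimizer is continuous and satisfies
\[
\|u\|_{C^{0,\gamma}(Q_k)}+\|Du\|_{L^2(Q_k)}\le C(n,A,k)\big(1+\|u\|_{L^2(Q_{2k})}\big)\qquad\text{for }k\ge1.
\]
\end{theorem}

We record a standard consequence.

\begin{lemma}\label{closed}
If minimizers $u_j$ converge to $u$ in $L^2_\loc$, the convergence is locally uniform and $u$ is a minimizer.
\end{lemma}

\begin{proof}
The first claim follows from Theorem \ref{GG}. The same theorem allows us to assume that $|Du_j|^2dx$ converges weakly to a Radon measure $\kappa$. Let $\varphi\in H^1_0(Q_r)$, and enlarge $r$ so that $\kappa(\partial Q_r)=0$. Take a cut-off function $\chi$ equal to $1$ on $Q_r$ and supported in $Q_{r+t}$, and compare $u_j$ with $\chi(u+\varphi)+(1-\chi)u_j$. By lower semicontinuity and \eqref{growth},
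\[
\int_{Q_r}F[u]\le\int_{Q_r}F[u+\varphi]+C\kappa\big(\overline{Q_{r+t}}\setminus Q_r\big)+C\int_{Q_{r+t}\setminus Q_r}(1+|Du|^2).
\]
Now let $t\to0$.
\end{proof}

From now on $(\Omega,\PP)$ is a standard probability space, with a jointly measurable, measure preserving and ergodic action $(\tau_y)_{y\in\R^n}$. We use the pointwise ergodic theorem, the ergodic decomposition, and the subadditive theorem in the following form \cite{AK,DMM}.

\begin{theorem}\label{AK}
Let $h(Q,\omega)$ be defined on boxes, measurable in $\omega$ and subadditive under finite partitions. Assume that $|h(Q,\omega)|\le C|Q|$ and $h(Q+y,\omega)=h(Q,\tau_y\omega)$. Then $R^{-n}h(Q_R,\cdot)$ converges to a constant, almost surely and in mean.
\end{theorem}

Let $\mathcal Y$ be the set of probability measures on $\Omega\times X$ with first marginal $\PP$. We give it the weakest topology for which $\mu\mapsto\EE_\mu f$ is continuous whenever $f$ is bounded, measurable in $\omega$ and continuous on $X$. The next statement collects basic facts on Young measures \cite{Bal}.

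\begin{theorem}\label{young}
The space $\mathcal Y$ is separable and metrizable. A sequence with tight marginals on $X$ has a convergent subsequence. If $f$ is jointly measurable, bounded below and lower semicontinuous on $X$, then $\mu\mapsto\EE_\mu f$ is lower semicontinuous.
\end{theorem}

\section{Lagrangians with a single period}\label{class}

We fix $\Lambda\ge1$ and consider Lagrangians $F:\R^n\times\R\times\R^n\to\R$ such that, for all $x,u,p,\xi$:
\begin{itemize}
\item[(H1)] $F$ is measurable in $x$ and of class $C^2$ in $(u,p)$;
\item[(H2)] $F(x,u+1,p)=F(x,u,p)$;
\item[(H3)] $\Lambda^{-1}|\xi|^2\le F_{pp}\,\xi\cdot\xi\le\Lambda|\xi|^2$;
\item[(H4)] $|F_{up}|\le\Lambda(1+|p|)$ and $|F_{uu}|\le\Lambda(1+|p|)^2$;
\item[(H5)] $|F(x,u,0)|+|F_p(x,u,0)|\le\Lambda$.
\end{itemize}
The letters $c$ and $C$, with or without indices, denote positive constants that depend only on $n$ and $\Lambda$.

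\begin{remark}
These are the conditions of \cite{Mo86} with periodicity and regularity in $x$ removed. They imply \eqref{growth} with $A=A(\Lambda)$. Since $F_u$ vanishes somewhere in each period, they also give $|F_u|\le\Lambda(1+|p|)^2$.
\end{remark}

For $\alpha\in\R^n$ and a box $Q$ we set
\[
m(\alpha,Q)=\min\Big\{\int_QF[u]\ :\ u-\alpha\cdot x\in H^1_0(Q)\Big\},\qquad
\sigma(\alpha)=\limsup_{R\to\infty}\frac{m(\alpha,Q_R)}{R^n}.
\]
We call $\sigma$ the \emph{effective Lagrangian}. Testing with $\alpha\cdot x$ shows that $|m(\alpha,Q)|\le C(1+|\alpha|^2)|Q|$, and that a function attaining the minimum satisfies
\begin{equation}\label{apriori}
\int_Q|Du|^2\le C(1+|\alpha|^2)|Q|.
\end{equation}
Bounded changes of the boundary datum have a negligible effect, in the following sense.

\begin{lemma}\label{layer}
Let $R\ge1$ and $M\ge1+|\alpha|$, and let $h:\R^n\to[-1,1]$ be $M$--Lipschitz. If $u-\alpha\cdot x-h\in H^1_0(Q_R)$, then
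\[
m(\alpha,Q_{R+2})\le\int_{Q_R}F[u]+CM^2R^{n-1}.
\]
\end{lemma}

\begin{proof}
Extend $u$ to $Q_{R+2}$ by $\alpha\cdot x+\chi h$, where $\chi$ is $1$--Lipschitz, equals $1$ on $Q_R$ and vanishes on $\partial Q_{R+2}$. Then use \eqref{growth}.
\end{proof}

\section{Separation of graphs and strict convexity}\label{sep}

The main result of this section is

\begin{theorem}\label{convex}
Let $F$ satisfy {\rm(H1)--(H5)}. For $\alpha\ne\beta$ and $M=1+|\alpha|+|\beta|$,
\[
\sigma(\alpha)+\sigma(\beta)-2\sigma\Big(\frac{\alpha+\beta}2\Big)\ge c\,M^2\exp\Big(-\frac{CM}{|\alpha-\beta|}\Big).
\]
In particular $\sigma$ is strictly convex.
\end{theorem}

We first describe the construction on which the proof is based. Fix $\eta\in(0,1]$ and define
\[
g(r)=r+\frac{\eta^2}{2(r+\eta)}\quad\text{for }0\le r\le\tfrac12,\qquad
\Theta(t)=\int_0^t\frac{d\tau}{\dist(\tau,\Z)+\eta}\quad\text{for }t\in\R.
\]
Then $0\le g\le1$ and $\frac12\le g'\le1$. The function $\Theta$ is increasing and $\Theta(t+1)=\Theta(t)+\ell$, whence
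\begin{equation}\label{theta}
|\Theta(t)-\ell t|\le\ell,\qquad\text{where }\ell=2\log\Big(1+\frac1{2\eta}\Big).
\end{equation}
Given two functions $u,v$ of class $H^1$, we put
\begin{equation}\label{wpm}
s=\frac{u+v}2,\qquad z=\frac{u-v}2,\qquad\rho=\dist(z,\Z),\qquad w^\pm(u,v)=s\pm g(\rho).
\end{equation}
At each point, $s+\rho$ and $s-\rho$ are two consecutive elements of the union of $u+\Z$ and $v+\Z$. Replacing $\rho$ by $g(\rho)$ separates them, mostly where they touch.

\begin{prop}\label{key}
With $w^\pm=w^\pm(u,v)$ and $N=1+|Du|+|Dv|$, we have almost everywhere
\[
F[w^+]+F[w^-]\le F[u]+F[v]-\eta^2\Big(\frac{|D\Theta(z)|^2}{4\Lambda}-5\Lambda^3N^2\Big).
\]
\end{prop}

\begin{proof}
Write $z=k+\iota\rho$ with $k\in\Z$ and $\iota=\pm1$. Since $Dz=0$ almost everywhere on $\{2z\in\Z\}$, the chain rule gives $D\rho=\iota Dz$ almost everywhere. Fix such a point $x$, put $P=Ds(x)$ and $\xi=D\rho(x)$, and define
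\[
\Phi(r,\theta)=F(x,s+r,P+\theta\xi)+F(x,s-r,P-\theta\xi),\qquad r\ge0,\quad0\le\theta\le1.
\]
We have $u=s+\iota\rho+k$ and $v=s-\iota\rho-k$. By (H2),
\[
F[u]+F[v]=\Phi(\rho,1),\qquad F[w^+]+F[w^-]=\Phi\big(g(\rho),g'(\rho)\big).
\]
The derivatives of $\Phi$ are
\[
\Phi_\theta=\int_{-1}^1\big(\theta F_{pp}\,\xi\cdot\xi+rF_{up}\cdot\xi\big)\,dt,\qquad
\Phi_r=\int_{-1}^1\big(\theta F_{up}\cdot\xi+rF_{uu}\big)\,dt,
\]
where the derivatives of $F$ are evaluated at $(x,s+tr,P+t\theta\xi)$. The vector $P+t\theta\xi$ lies on the segment joining $Du$ and $Dv$. Hence (H3) and (H4) give, for $\theta\ge\frac12$,
\[
\Phi_\theta\ge\Lambda^{-1}|\xi|^2-2\Lambda Nr|\xi|,\qquad|\Phi_r|\le2\Lambda N|\xi|+2\Lambda N^2r.
\]
We move from $(\rho,1)$ to $(\rho,g'(\rho))$ and then to $(g(\rho),g'(\rho))$. Observe that
\[
1-g'(\rho)=\frac{\eta^2}{2(\rho+\eta)^2},\qquad g(\rho)-\rho=\frac{\eta^2}{2(\rho+\eta)},\qquad g(\rho)\le\rho+\eta.
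\]
With $G=|\xi|/(\rho+\eta)=|D\Theta(z)|$ we obtain
\[
\Phi\big(g(\rho),g'(\rho)\big)-\Phi(\rho,1)\le\frac{\eta^2}2\Big(-\frac{G^2}\Lambda+4\Lambda NG+2\Lambda N^2\Big).
\]
The assertion follows from $4\Lambda NG\le G^2/(2\Lambda)+8\Lambda^3N^2$ and $\Lambda\ge1$.
\end{proof}

The parameter $\eta$ will be chosen as follows. Let $c_1,C_1>0$ and $0<d\le2M$, and set $K=\max\{2,(2C_1/c_1)^{1/2}\}$. Since $KM/d\ge1>2\log\frac32$, there is $\eta\in(0,1]$ with $\ell=KM/d$. It satisfies $\eta\ge\frac12e^{-\ell/2}$, and so
\begin{equation}\label{choice}
\eta^2\big(c_1\ell^2d^2-C_1M^2\big)\ge\frac{C_1}4\,M^2e^{-KM/d}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{convex}]
Fix $\eta$. Let $u$ and $v$ attain $m(\alpha,Q_R)$ and $m(\beta,Q_R)$, and set $z_0(x)=\frac12(\alpha-\beta)\cdot x$. By \eqref{apriori}, $\int_{Q_R}N^2\le CM^2R^n$.

Since $\Theta$ is Lipschitz, $\Theta(z)-\Theta(z_0)\in H^1_0(Q_R)$. The divergence theorem and \eqref{theta} then give
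\[
\int_{Q_R}D\Theta(z)=\int_{Q_R}D\Theta(z_0)=\frac\ell2(\alpha-\beta)R^n+O(\ell R^{n-1}).
\]
By Jensen's inequality,
\[
\int_{Q_R}|D\Theta(z)|^2\ge\Big(\frac{\ell^2}4|\alpha-\beta|^2-o(1)\Big)R^n\qquad\text{as }R\to\infty.
\]
The boundary values of $w^\pm$ are $\frac12(\alpha+\beta)\cdot x\pm g(\dist(z_0,\Z))$, so Lemma \ref{layer} applies to both functions. Integrating Proposition \ref{key} we get
\begin{align*}
2m\Big(\frac{\alpha+\beta}2,Q_{R+2}\Big)\le{}&m(\alpha,Q_R)+m(\beta,Q_R)\\
&-\eta^2\big(c_1\ell^2|\alpha-\beta|^2-C_1M^2\big)R^n+o(R^n).
\end{align*}
Divide by $R^n$, take the upper limit, and apply \eqref{choice} with $d=|\alpha-\beta|$. This proves the inequality. Finally, $\sigma$ is locally bounded and midpoint convex, hence convex, and the inequality rules out segments in its graph.
\end{proof}

The same argument applies to homogenization limits.

\begin{theorem}\label{gamma}
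Let $U\subset\R^n$ be bounded and open, let $\eps_j\to0$, and let $F_j$ satisfy {\rm(H1)--(H5)} with the same $\Lambda$. Assume that the functionals
\[
I_j(u)=\int_UF_j\Big(\frac x{\eps_j},\frac u{\eps_j},Du\Big)\,dx,
\]
set to $+\infty$ outside $H^1(U)$, $\Gamma$--converge in $L^2(U)$ to $I$. Let $u,v\in H^1(U)$ with $d=\|Du-Dv\|_{L^2}>0$, and put $M^2=|U|+\|Du\|_{L^2}^2+\|Dv\|_{L^2}^2$. Then
\[
I(u)+I(v)-2I\Big(\frac{u+v}2\Big)\ge c\,M^2e^{-CM/d}.
\]
In particular $I$ has at most one minimum point in each class $u_0+H^1_0(U)$ with $u_0\in H^1(U)$.
\end{theorem}

\begin{proof}
Let $u_j\to u$ and $v_j\to v$ be recovery sequences. By \eqref{growth} we have $I(u)+I(v)\le CM^2$, and therefore
\[
\limsup_j\int_U(1+|Du_j|+|Dv_j|)^2\le CM^2.
\]
Apply Proposition \ref{key} to $F_j$ in the variables $x/\eps_j$, $u/\eps_j$. With $z_j=(u_j-v_j)/(2\eps_j)$, the resulting functions are
\[
w_j^\pm=\tfrac12(u_j+v_j)\pm\eps_j\,g\big(\dist(z_j,\Z)\big),
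\]
and both converge to $\frac12(u+v)$ in $L^2(U)$. By \eqref{theta}, $\eps_j\Theta(z_j)\to\frac\ell2(u-v)$ in $L^2(U)$, so
\[
\liminf_j\int_U|D(\eps_j\Theta(z_j))|^2\ge\frac{\ell^2d^2}4.
\]
The $\Gamma$--liminf inequality now gives
\[
2I\Big(\frac{u+v}2\Big)\le I(u)+I(v)-\eta^2\big(c_1\ell^2d^2-C_1M^2\big),
\]
and we conclude by \eqref{choice}.
\end{proof}

\section{Random minimal laminations}\label{rand}

In this section $F(x,u,p,\omega)$ is jointly measurable, satisfies (H1)--(H5) for every $\omega\in\Omega$, and is stationary:
\[
F(x+y,u,p,\omega)=F(x,u,p,\tau_y\omega).
\]
The group $\R^n$ acts on $\Omega\times X$ by $T_y(\omega,[u])=(\tau_y\omega,[u(\cdot+y)])$. Because of (H2), the energy density $F[u]$ depends only on $(\omega,[u])$.

\begin{definition}
A \emph{stationary surface} is a $T$--invariant measure $\mu\in\mathcal Y$ such that $u\in H^1_\loc$ almost surely and $\EE_\mu\int_{Q_1}|Du|^2<\infty$. Its \emph{slope} and its \emph{energy} are
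\[
a(\mu)=\EE_\mu\int_{Q_1}Du,\qquad\En(\mu)=\EE_\mu\int_{Q_1}F[u].
\]
\end{definition}

We do not require $[u]$ to be a function of $\omega$. By invariance, integration over any bounded Borel set $E$ in place of $Q_1$ multiplies these means by $|E|$. Our aim is to prove

\begin{theorem}\label{lamination}
For every $\alpha\in\R^n$ there is a measurable family $\omega\mapsto\M_\alpha(\omega)$ of closed subsets of $L^2_\loc(\R^n)$ with the following properties.
\begin{itemize}
\item[(i)] Almost surely, $\M_\alpha(\omega)$ is a nonempty, totally ordered set of minimizers for $F(\cdot,\omega)$, invariant under $u\mapsto u\pm1$.
\item[(ii)] Almost surely, every $u\in\M_\alpha(\omega)$ satisfies $u(x)=\alpha\cdot x+o(|x|)$ as $|x|\to\infty$.
\item[(iii)] For every $y$, almost surely $\M_\alpha(\tau_y\omega)=\{u(\cdot+y):u\in\M_\alpha(\omega)\}$.
\item[(iv)] There exist ergodic stationary surfaces of slope $\alpha$ that are carried by minimizers. Each of them has energy $\sigma(\alpha)$ and satisfies $u\in\M_\alpha(\omega)$ almost surely.
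\end{itemize}
\end{theorem}

The proof requires several steps. We begin by checking that $\sigma$ is deterministic. For $b\in\R$ let $m_b(\alpha,Q,\omega)$ be the minimal energy on $Q$ with boundary datum $\alpha\cdot x+b$. It is periodic in $b$. It is also continuous in $b$, by the bound on $F_u$ and \eqref{apriori}. We put $\overline m=\max_bm_b$.

\begin{lemma}\label{limit}
For every $\alpha$, the quantities $R^{-n}m(\alpha,Q_R,\cdot)$ and $R^{-n}\overline m(\alpha,Q_R,\cdot)$ converge almost surely and in mean to the same constant.
\end{lemma}

\begin{proof}
The function $\overline m(\alpha,\cdot,\cdot)$ satisfies the assumptions of Theorem \ref{AK}. Clearly $m\le\overline m$. Lemma \ref{layer}, applied to $F(x,u+b,p,\omega)$ with $h=-b$ and $b\in[0,1]$, gives
\[
\overline m(\alpha,Q_{R+2})\le m(\alpha,Q_R)+C(1+|\alpha|^2)R^{n-1}.\qedhere
\]
\end{proof}

We keep the notation $\sigma(\alpha)$ for this constant. By Theorem \ref{convex}, it is a strictly convex function of $\alpha$.

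\begin{lemma}\label{ergodic}
Let $\mu$ be an ergodic stationary surface of slope $\alpha$. Then $R^{-1}u(R\,\cdot)\to\alpha\cdot x$ in $L^2_\loc$ almost surely, and $\En(\mu)\ge\sigma(\alpha)$. Equality holds if $\mu$ is carried by minimizers.
\end{lemma}

\begin{proof}
By the ergodic theorem, the following holds almost surely as $R\to\infty$. The averages of $F[u]$ and $|Du|^2$ over $Q_R$ converge to their means, and $Du(R\,\cdot)\rightharpoonup\alpha$ weakly in $L^2_\loc$.

Let $b(R)$ be the average of $u$ over $Q_R$. By Rellich's theorem, $R^{-1}(u(R\,\cdot)-b(R))\to\alpha\cdot x$ in $L^2_\loc$. Averaging this over $Q_2$ gives $b(2R)-b(R)=o(R)$, and summing over dyadic scales gives $b(R)=o(R)$. This proves the first claim.

Fix $t\in(0,1)$. Let $\chi$ be a cut-off function equal to $1$ on $Q_{tR}$ and supported in $Q_R$, with $|D\chi|\le C/((1-t)R)$. Put
\[
e_R=C\int_{Q_R\setminus Q_{tR}}\big(1+|\alpha|^2+|Du|^2+|D\chi|^2|u-\alpha\cdot x|^2\big).
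\]
By the above, $\lim_{t\to1}\limsup_{R\to\infty}R^{-n}e_R=0$. The competitor $\chi u+(1-\chi)\,\alpha\cdot x$ yields
\[
m(\alpha,Q_R)\le\int_{Q_R}F[u]+e_R,
\]
hence $\sigma(\alpha)\le\En(\mu)$.

Suppose now that $u$ is a minimizer. Let $v$ attain $m(\alpha,Q_{tR})$, and extend it by $\alpha\cdot x$. Comparing $u$ with $\chi v+(1-\chi)u$ we obtain
\[
\int_{Q_R}F[u]\le m(\alpha,Q_{tR})+e_R,
\]
which gives the opposite inequality.
\end{proof}

A stationary surface $\mu$ with $\En(\mu)=\sigma(a(\mu))$ will be called a \emph{ground state}.

\begin{prop}\label{ground}
The following holds.
\begin{itemize}
\item[(i)] Every stationary surface satisfies $\En(\mu)\ge\sigma(a(\mu))$. Almost all ergodic components of a ground state of slope $\alpha$ are ground states of slope $\alpha$.
\item[(ii)] There is a ground state of every slope.
\item[(iii)] Ground states are carried by minimizers.
\end{itemize}
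\end{prop}

\begin{proof}
(i) Since $\PP$ is ergodic, almost all ergodic components of $\mu$ have marginal $\PP$, and so they are stationary surfaces. The inequality follows from Lemma \ref{ergodic} and Jensen's inequality. If equality holds, the strict convexity of $\sigma$ forces almost all components to have slope $a(\mu)$ and energy $\sigma(a(\mu))$.

(ii) Fix $\alpha$ and $R\ge1$. From a countable dense subset of $H^1_0(Q_R)$ select $\varphi_{\omega,b}$, measurably in $(\omega,b)\in\Omega\times\R/\Z$, so that the energy of $\alpha\cdot x+b+\varphi_{\omega,b}$ on $Q_R$ is at most $\overline m(\alpha,Q_R,\omega)+1$. Extend $\varphi_{\omega,b}$ by zero. Let $(\zeta,b)$ be uniformly distributed on $(\R^n/R\Z^n)\times(\R/\Z)$ and independent of $\omega$, and set
\[
u(x)=\alpha\cdot x+b+\sum_{y\in\zeta+R\Z^n}\varphi_{\tau_y\omega,\,b+\alpha\cdot y}(x-y).
\]
A translation by $y$ changes $(\omega,\zeta,b)$ into $(\tau_y\omega,\zeta-y,b+\alpha\cdot y)$, which has the same law. So the law $\mu_R$ of $(\omega,[u])$ is a stationary surface. Its slope is $\alpha$, and
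\[
\En(\mu_R)\le R^{-n}\big(\EE_\PP\,\overline m(\alpha,Q_R)+1\big)\longrightarrow\sigma(\alpha).
\]
Consequently $\EE_{\mu_R}\int_{Q_k}|Du|^2\le C(1+|\alpha|^2)k^n$ for all $k$. By the theorems of Poincar\'e and Rellich, the marginals on $X$ are tight.

By Theorem \ref{young} a subsequence converges to some $\mu\in\mathcal Y$. The limit is invariant, because composition with $T_y$ preserves the class of test functions. It satisfies $\En(\mu)\le\sigma(\alpha)$ by lower semicontinuity, and so it is a stationary surface.

To identify its slope, take $\chi\in C_c^\infty(Q_1)$ with integral $1$. The slope of any stationary surface is the mean of $-\int u\,D\chi$. This function is continuous on $X$, and its second moments under $\mu_R$ are bounded. Hence $a(\mu)=\alpha$, and $\mu$ is a ground state by (i).

(iii) Let $\mu$ be a ground state which is not carried by minimizers. By density, there are $L>0$ and a fixed $\varphi\in C_c^\infty(Q_L)$ such that
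\[
\Delta(\omega,[u])=\int_{Q_L}\big(F[u]-F[u+\varphi]\big)
\]
is positive with positive probability. Let $\zeta$ be uniform on $\R^n/L\Z^n$ and independent of $(\omega,[u])$. Add $\varphi(\cdot-y)$ to $u$ for every $y\in\zeta+L\Z^n$ with $\Delta(T_y(\omega,[u]))>0$. The result is a stationary surface with the same slope and with energy $\En(\mu)-L^{-n}\EE_\mu\Delta^+$. This contradicts (i).
\end{proof}

The next step is the absence of crossings. We denote by $(\mu_\omega)$ the disintegration of $\mu\in\mathcal Y$ over $\Omega$.

\begin{prop}\label{order}
Let $\mu$ be a ground state. For almost every $\omega$ and $\mu_\omega\otimes\mu_\omega$--almost every $([u],[v])$, there is $k\in\Z$ such that $k\le u-v\le k+1$ on $\R^n$.
\end{prop}

\begin{proof}
Let $\alpha=a(\mu)$. The measure $\pi=\int\delta_\omega\otimes\mu_\omega\otimes\mu_\omega\,d\PP$ is invariant under simultaneous translations. Fix $\eta\in(0,1]$ and consider the four classes
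\[
[w^\pm(u+j,v)],\qquad j=0,1,
\]
defined by \eqref{wpm}. Adding integers to $u$ and $v$ only permutes them, and the construction commutes with translations. Choosing one of the four at random therefore defines a stationary surface $\nu$. Since $Dw^++Dw^-=Du+Dv$, its slope is $\alpha$. By Proposition \ref{ground} (i), $\En(\nu)\ge\sigma(\alpha)=\En(\mu)$.

Put $f=u-v$. For the pair $(u+j,v)$ we have
\[
|D\Theta(z)|=\frac{|Df|}{\dist(f+j,2\Z)+2\eta}.
\]
We integrate Proposition \ref{key}, average over $j$ and divide by $\eta^2$. At each point $\dist(f+j,2\Z)=\dist(f,\Z)$ for one value of $j$, so
\[
\EE_\pi\int_{Q_1}\frac{|Df|^2}{(\dist(f,\Z)+2\eta)^2}\le40\Lambda^4\,\EE_\pi\int_{Q_1}(1+|Du|+|Dv|)^2.
\]
The right-hand side does not depend on $\eta$. By monotone convergence and invariance, $\pi$--almost surely
\begin{equation}\label{logbound}
\sup_\eta\int_{Q_R}\frac{|Df|^2}{(\dist(f,\Z)+2\eta)^2}<\infty\qquad\text{for every }R.
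\end{equation}

Take such an $f$, and let $k$ be an integer for which $\{f\le k\}$ has positive measure. The functions
\[
\log\Big(1+\frac{\min\{(f-k)^+,1/2\}}{2\eta}\Big)
\]
vanish on that set. By \eqref{logbound} their gradients are bounded in $L^2_\loc$, uniformly in $\eta$. Poincar\'e's inequality then bounds the functions themselves in $L^2_\loc$. Letting $\eta\to0$ we find that $f\le k$ almost everywhere.

Thus, for each integer $k$, either $f\le k$ almost everywhere or $f>k$ almost everywhere. The first alternative holds for large $k$ and the second for very negative $k$. Since $f$ is continuous, the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lamination}]
The ground states of slope $\alpha$ form a nonempty subset of the separable metrizable space $\mathcal Y$. Following the device of \cite{DS}, we take a dense sequence $(\mu_j)_{j\ge1}$ in this set and put
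\[
\mu^*=\sum_j2^{-j}\mu_j.
\]
This is again a ground state of slope $\alpha$. Let $S(\omega)\subset X$ be the support of $\mu^*_\omega$, and define
\[
\M_\alpha(\omega)=\{u:[u]\in S(\omega)\}.
\]
This family is measurable, and its members are nonempty, closed and invariant under $u\mapsto u\pm1$. Property (iii) follows from the invariance of $\mu^*$.

By Proposition \ref{ground} (iii), minimizers are dense in $\M_\alpha(\omega)$ for almost every $\omega$. Hence all its elements are minimizers, by Lemma \ref{closed}. The condition in Proposition \ref{order} defines a closed subset of $X\times X$, so it holds on the whole of $S(\omega)\times S(\omega)$. Any two elements of $\M_\alpha(\omega)$ are therefore ordered and at bounded distance from each other. This proves (i).

It is now enough to check (ii) for one element of $\M_\alpha(\omega)$. By Proposition \ref{ground} (i) and Lemma \ref{ergodic}, $\mu^*$--almost surely $R^{-1}u(R\,\cdot)\to\alpha\cdot x$ in $L^2_\loc$. The rescaled functions are minimizers for the Lagrangians $F(Rx,Ru,p,\omega)$, which satisfy \eqref{growth} with the same constant. By Theorem \ref{GG} the convergence is locally uniform, and this is (ii).

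The existence claim in (iv) follows from Proposition \ref{ground}. Let $\mu$ be any ergodic stationary surface of slope $\alpha$ carried by minimizers. By Lemma \ref{ergodic} it is a ground state, hence a limit of measures $\mu_j$. The function
\[
(\omega,[u])\mapsto\min\{1,\dist([u],S(\omega))\}
\]
is bounded, measurable in $\omega$ and continuous on $X$. Its mean vanishes for every $\mu_j$, and so it vanishes for $\mu$.
\end{proof}

\begin{remark}
The measure $\mu^*$ is an average of surfaces as in (iv). Hence $\M_\alpha$ is, up to null sets, the smallest measurable closed family that carries all of them, and it does not depend on the sequence $(\mu_j)$.
\end{remark}

\section{Open questions}\label{open}

Theorem \ref{lamination} treats one slope at a time, and its exceptional set depends on the slope.

\medskip
(1) \emph{Is it true that, almost surely, minimizers of every slope exist simultaneously?}
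\medskip

The theorem gives no information on the size of the lamination or on the smoothness of $\sigma$. In periodic media, corners of $\sigma$ are related to gaps in the laminations; see \cite{CGN} for the case of perimeters.

\medskip
(2) \emph{For which media with a finite range of dependence is $\sigma$ differentiable, and when does $\M_\alpha(\omega)$ consist of the integer translates of a single function?}
\medskip

Finally, our arguments use uniform convexity and superlinear growth in the gradient, so they do not cover the perimeter functionals of \cite{CdL}.

\medskip
(3) \emph{Which normals admit minimal laminations for a stationary ergodic perimeter functional with one period?}

\appendix
\section{}

We show that the modulus in Theorem \ref{convex} has the right order, that (H2) cannot be relaxed to quasi-periodicity, and that the term $o(|x|)$ in Theorem \ref{lamination} need not be bounded.

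\begin{example}\label{ex1}
Let $F=\frac12|p|^2+\frac12\sin^2\pi u$, so that $\sigma(0)=0$. Integrating $F[u]\ge|\partial_1u|\,|\sin\pi u|$ along lines parallel to $e_1$ gives $\sigma(\delta e_1)\ge2\delta/\pi$ for $\delta>0$.

For an upper bound, take the heteroclinic $h(t)=\frac2\pi\arctan e^{\pi t}$, whose energy is $2/\pi$. Let $\delta\le1$ and $T=1/(2\delta)$. The function $h(t)+h(-T)\,t/T$ increases from $0$ to $1$ on $[-T,T]$, with energy at most $2/\pi+Ce^{-c/\delta}$. Repeating this profile and using Lemma \ref{layer} we obtain $\sigma(\delta e_1)\le2\delta/\pi+Ce^{-c/\delta}$. Therefore
\[
\sigma(\delta e_1)+\sigma(0)-2\sigma(\delta e_1/2)\le Ce^{-c/\delta}.
\]
\end{example}

\begin{example}\label{ex2}
This example uses a potential of the type considered in \cite{LS}. Let $n=1$ and $F=\frac12(p^2+f(u)^2)$, where
\[
f(u)=\big(\sin^2\pi u+\sin^2\pi\sqrt2\,u\big)^{1/2}.
\]
All the assumptions hold except (H2). Denote by $\langle\cdot\rangle$ the mean of a quasi-periodic function. As in Example \ref{ex1}, $\sigma(\alpha)\ge\alpha\langle f\rangle$ for $\alpha>0$. The number
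\[
B=\int_0^1\!\!\int_0^1\big(\sin^2\pi s+\sin^2\pi t\big)^{-1/2}\,ds\,dt
\]
is finite, and $\langle(f^2+\kappa)^{-1/2}\rangle<B$ for every $\kappa>0$.

Let $0<\alpha\le1/B$. For large $R$, the solution of $u'=(f(u)^2+\kappa)^{1/2}$ goes from $-\alpha R/2$ to $\alpha R/2$ in a time less than $R$. The remaining time can be spent at $u=0$ at no cost. Since $F[u]\le(u')^2$ along this path, we get $\sigma(\alpha)\le\alpha\langle(f^2+\kappa)^{1/2}\rangle$. Letting $\kappa\to0$ shows that $\sigma(\alpha)=\alpha\langle f\rangle$ on $[0,1/B]$, so $\sigma$ is not strictly convex.
\end{example}

\begin{example}\label{ex3}
Let $\phi(x)=\sum_{k\ge1}2^k\sin(4^{-k}x_1)$ and $F=\frac12|p-D\phi(x)|^2$. The gradient of $\phi$ is almost periodic with mean zero, so $\phi$ is sublinear. If $\phi$ were bounded, it would be almost periodic by the Bohl--Bohr theorem, which is impossible because its Fourier coefficients would be unbounded.

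The minimizers are the sums of $\phi$ and a harmonic function. Those of the form $\alpha\cdot x+o(|x|)$ are therefore $\alpha\cdot x+\phi+\text{const}$, and none of them is at bounded distance from a plane. The same holds for every element of the hull of $D\phi$, which is a stationary ergodic medium.
\end{example}

\end{document}
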